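\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\bv}{\mathbf v}

\title{Simultaneous Non-Vanishing of Half-Integral Weight $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take finitely many $L$-series of half-integral weight cusp forms, each shifted by an arbitrary character modulo a large prime $q$. We show unconditionally that they are simultaneously non-zero at $s=\frac12$ for a positive proportion of the twists modulo $q$. We also find the order of magnitude of the moments up to the second. The proof evaluates a second moment twisted by a resonator which acts on many scales at once.
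\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\geqslant 5/2$ be half an odd integer, let $4\mid N$, and let
$$f(z)=\sum_{n\geqslant1}a_f(n)n^{(k-1)/2}e(nz)\in S_k(N,\psi)$$
be a cusp form. For a character $\chi$ modulo a prime $q\nmid N$, the series $L(s,f,\chi)=\sum a_f(n)\chi(n)n^{-s}$ is entire and has a functional equation of degree two. The theory of Hecke operators does not provide it with an Euler product. For Kohnen newforms of level $4$ and weight in $\frac12+2\mathbb Z$, and for $q\equiv1\pmod 4$, Dunn and Zaharescu \cite{DZ} proved that
\begin{equation}\label{DZ}
\frac1{q-2}\sum_{\chi\neq1}|L(\tfrac12,f,\chi)|^2=c_1(f)\log q+c_2(f)+O(q^{-1/600+\varepsilon}).
\end{equation}
Together with K\i ral's bound $L(\frac12,f,\chi)\ll q^{3/8+\theta/4+\varepsilon}$ \cite{Ki}, where $\theta=7/64$, this gives $\gg q^{1/4-\theta/2-\varepsilon}$ non-zero central values. Dunn and Zaharescu remark that a mollified version of \eqref{DZ} would lead to a positive proportion, but do not pursue it. To our knowledge no positive proportion has been established.

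For Euler products, simultaneous non-vanishing is limited by the number of moments that can be computed. Zacharias \cite{Za} showed that three Dirichlet $L$-values $L(\frac12,\chi\chi_i)$ are simultaneously non-zero for a positive proportion of $\chi$ modulo $q$. Bui, Florea and Milinovich (see \cite{BFM}) reached four, under the Generalized Riemann Hypothesis and for $\chi_i$ of small conductor. In half-integral weight we treat any number of $L$-functions, without using any of their moments beyond the second.

\begin{theorem}\label{Main}
Let $f_1,\dots,f_r$ be non-zero cusp forms of half-integral weights $\geqslant5/2$, with arbitrary levels and nebentypus characters, and let $H>0$. There are $c>0$ and $q_0$ such that, for every prime $q\geqslant q_0$ and all characters $\chi_1,\dots,\chi_r$ modulo $q$,
$$\#\Big\{\chi \ (\mathrm{mod}\ q)\ :\ |L(\tfrac12,f_i,\chi\chi_i)|\geqslant H\sqrt{\log q}\ \text{ for } i=1,\dots,r\Big\}\geqslant cq.$$
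\end{theorem}

The forms need not be distinct, and they need not be Hecke eigenforms. Our argument gives no numerical value for $c$. The scale $\sqrt{\log q}$ is the correct one, as our second result shows. We write $\chi_\square$ for the Legendre symbol modulo $q$.

\begin{theorem}\label{Moments}
For $f\ne0$ as above, $0<\beta\leqslant2$ and large primes $q$,
$$\frac1q\sum_{\chi\neq1,\chi_\square}|L(\tfrac12,f,\chi)|^\beta\asymp_{f,\beta}(\log q)^{\beta/2}.$$
\end{theorem}

\subsection{Outline of the Proof}
Replace $\chi$ by a random multiplicative function $X$. We show that, conditionally on the small primes,
$$\alpha\longmapsto(\log q)^{-1/2}\sum_{n\leqslant q^\alpha}a_f(n)X(n)n^{-1/2}$$
has asymptotically the moments of a complex Brownian motion. This requires cancellation in bilinear forms with kernel $a_f(mn)$, even when $m$ and $n$ have nearly the same size. We deduce it from a large sieve inequality of Friedlander and Iwaniec \cite{FI}.

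The increment over $(\alpha/2,\alpha]$ has size $\sqrt\alpha$. Weighting by a polynomial of degree $b/\alpha$ in this increment moves its mean by about $\sqrt b$, and the weight has length about $q^b$. Neither the gain nor the cost depends on $\alpha$. We do this on $J$ dyadic ranges of $\alpha$, with $b$ of size $\delta/J$. The total length is then $q^\delta$, and the total shift $\sqrt{J\delta}$ is as large as we please.

The rest of the approximate functional equation is unaffected by the weight, which would be false for an Euler product. To control it we need one twisted second moment for each form. Chebyshev's inequality and the equidistribution of the root numbers finish the proof.

The weight is a resonator in the sense of Soundararajan \cite{So}. Products of truncated exponentials over several ranges appear in \cite{RS}, where they are applied to sums over primes. Conditioning on small primes, and the resulting Gaussian mixtures, are familiar from the work of Harper \cite{Ha} and Gorodetsky and Wong \cite{GW}.

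\subsection{Notations and conventions}
Implied constants may depend on the fixed forms. The letters $A$ and $\kappa$ denote a large and a small positive constant, not always the same. We write $n\sim K$ for $K\leqslant n<2K$. Put $\cL=\log q$. Let $Z$ be a power of $2$ with $\log Z=(\log\cL)^2+O(1)$, and let $Z_1=\exp((\log\cL)^5)$. An integer is \emph{smooth} if all its prime factors are $\leqslant Z$, and \emph{rough} if all are $>Z$. The smooth part of $n$ is $s(n)$. A quantity is \emph{negligible} if it is $O(\cL^{-A})$ for every $A$.

\section{Background}

\subsection{Forms of Half-Integral Weight}
We use the following facts from \cite{Sh}. The functions $f(uz)$ and
$$f_u(z):=u^{-(k+1)/2}\sum_{b\,(u)}f\Big(\frac{z+b}u\Big),\qquad a_{f_u}(m)=a_f(um),$$
belong to $S_k(Nu,\psi\leg{4u}{\cdot})$, and $f(z+a/c)$ is a cusp form for $\Gamma_1(Nc^2)$. The functions
$$f^*(z)=(-i\sqrt Nz)^{-k}f(-1/Nz),\qquad \tilde f(z)=\overline{f^*(-\bar z)}$$
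are cusp forms of weight $k$ and level $N$.

Put $\|f\|_\infty=\sup y^{k/2}|f|$. Then $\|f_u\|_\infty\leqslant\sqrt u\,\|f\|_\infty$ and $a_f(n)\ll_k\|f\|_\infty\sqrt n$. We also have $a_f(n)\ll_f n^{1/3}$ (see \cite{I2}). By the Rankin--Selberg method, the limit
$$c(f)=\lim_{x\to\infty}x^{-1}\sum_{n\leqslant x}|a_f(n)|^2$$
exists. Up to a positive factor depending only on $k$, it is the mean value of $y^k|f|^2$ on $\Gamma_0(N)\backslash\mathbb H$. In particular $c(f^*)=c(f)$.

Let $(c,N)=1$ and $cd-Nbb'=1$, with $c\geqslant 1$. Applying $\left(\begin{smallmatrix}d&b\\Nb'&c\end{smallmatrix}\right)$ to the point $-1/(N(z+b'/c))$ gives
\begin{equation}\label{Transform}
f\Big(\frac bc-\frac1{Nc^2z}\Big)=\omega_c\leg{b'}c(-i\sqrt Ncz)^kf^*\Big(z+\frac{b'}c\Big),
\end{equation}
where $|\omega_c|=1$ and $\omega_c$ does not depend on $b$.

\begin{lemma}\label{Fricke}
Let $n$ be squarefree and prime to $N$. The normalized coefficients of $(f_n)^*$ are supported on the integers $jd^2$ with $d\mid n$ and $(j,n/d)=1$, where they have modulus $\sqrt d\,|a_{f^*}(j)|$. Consequently $c(f_n)\leqslant c(f)\sigma(n)/n$.
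\end{lemma}
\begin{proof}
In the sum defining $f_n(-1/Nnz)$, reduce $b/n$ to a fraction with denominator $c=n/d$. Apply \eqref{Transform} at $d^2z$ and evaluate the quadratic Gauss sum over $b'$. Different $d$ give disjoint supports, since $(jd^2,n)=d$. Finally $c((f_n)^*)\leqslant\sum_{d|n}d\cdot d^{-2}c(f^*)$.
\end{proof}

\subsection{The Functional Equation}
Put $\Omega(x)=\Gamma(k/2,2\pi x/\sqrt N)/\Gamma(k/2)$. This function decreases from $1$ to $0$, decays exponentially, and equals $1+O(x^{k/2})$. Define
$$A_f(\chi)=\cL^{-1/2}\sum_{n\geqslant1}\frac{a_f(n)\chi(n)}{\sqrt n}\Omega\Big(\frac nq\Big).$$

\begin{lemma}\label{AFE}
For $\chi\neq1,\chi_\square$ we have
$$\cL^{-1/2}L(\tfrac12,f,\chi)=A_f(\chi)+\epsilon_f(\chi)\overline{A_{\tilde f}(\chi\chi_\square)},\qquad|\epsilon_f(\chi)|=1.$$
For $j\neq0$ and $q\nmid u$ we have $\sum_{\chi\ne1,\chi_\square}\epsilon_f(\chi)^j\chi(u)\ll_jq^{1/2}$.
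\end{lemma}
\begin{proof}
Sum \eqref{Transform}, with $c=q$, against $\bar\chi(b)$. This shows that the Fricke involution of level $Nq^2$ sends the twist of $f$ by $\chi$ to $\epsilon_f(\chi)$ times the twist of $f^*$ by $\bar\chi\chi_\square$, where, in terms of Gauss sums,
$$\epsilon_f(\chi)=\omega_q\,\chi(N)g(\chi)g(\chi\chi_\square)/q.$$
Splitting the Mellin integral at $y=1/(q\sqrt N)$ gives the formula. Now open the $2|j|$ Gauss sums and sum over all $\chi$. Up to $O(1)$, we obtain $(q-1)q^{-|j|}$ times a Kloosterman sum of rank $2|j|$ with multiplicative characters. By Deligne's theorem \cite[Theorem 4.1.1]{Ka}, that sum is at most $2|j|q^{|j|-1/2}$.
\end{proof}

\subsection{Mean Squares of the Coefficients}
We drop the index $f$ when there is only one form.

\begin{lemma}\label{MeanSquare}
We have $\sum_{m\leqslant M}|a(mn)|^2\ll\rho(n)(M+n)$, where $\rho(n)=(\sigma(n)/n)^2\tau(n^\sharp)^A$ and $n^\sharp$ is the powerful part of $n$. In particular $\rho$ is bounded on average.
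\end{lemma}
\begin{proof}
An orbit of $\Gamma_0(Nn)$ meets $[0,1)\times(1/M,\infty)$ in $O(1+M/n)$ points \cite[Lemma 2.10]{I3}. Integrate $y^k|f_n|^2$ over this region and apply Parseval. This bounds our sum by $O((M+n)c(f_n)\sigma(n)/n)$.

Write $n=n_0n_1$, where $n_1$ is the product of the primes $p\nmid N$ dividing $n$ exactly once. Lemma \ref{Fricke} gives $c(f_n)\leqslant c(f_{n_0})\sigma(n)/n$. It therefore suffices to prove $c(f_n)\ll\tau(n)^A$ for all $n$.

For squarefree $t$, the Shimura lift \cite{Sh,Ci} shows that
$$\sum_{d|e}\psi_t(d)d^{-1/2}a(te^2/d^2)$$
is the $e$-th normalized coefficient of a form in $S_{2k-1}(N/2,\psi^2)$. Here $\psi_t$ is a Dirichlet character. This space is finite-dimensional and independent of $t$. Deligne's bound and M\"obius inversion therefore give, for a fixed $j_0$,
$$|a(te^2)|\ll\tau_3(e)\sum_{j\leqslant j_0}|a(tj^2)|.$$
If $n\mid te^2$, then $n_e=n/(n,e^2)$ is a squarefree divisor of $t$. Lemma \ref{Fricke}, applied to finitely many forms, gives $c(f_{j^2n_e})\ll\tau(n)$. Summing over $t$ and then over $e$, by dominated convergence,
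$$c(f_n)\ll\tau(n)\sum_e\tau_3(e)^2(n,e^2)e^{-2}\ll\tau(n)^A.\qedhere$$
\end{proof}

\begin{lemma}\label{Divisor}
Fix $C>0$ and let $1\leqslant x\leqslant q^{C}$.
\begin{enumerate}
\item[(a)] $\sum_{n\leqslant x}|a(n)|^2\tau(n)^C\ll x\cL^{A}$ and $\sum_{n\leqslant x}|a(n)|^2\tau(s(n))^C\ll x\cL^{o(1)}$.
\item[(b)] The quantity $x^{-1}\sum_{n\leqslant x,\ s(n)>Z_1}|a(n)|^2\tau(n)^C$ is negligible.
\item[(c)] If $K\ll\sqrt x$, then $\sum_{n\sim K}\sum_{m\leqslant x/K}|a(mn)|^2\tau(s(mn))^C\ll x\cL^{o(1)}$.
\item[(d)] For every prime $p$, $\sum_{n\leqslant x,\ p|n}|a(n)|^2/n\ll p^{-1/6}\cL$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply the inequality $\tau(m)^C\ll\sum_{d|m,\ d\leqslant\sqrt m}\tau(d)^{A}$ of \cite{La} with $m=n$ or $m=s(n)$, and then use Lemma \ref{MeanSquare}. In the second case $d$ is smooth and we obtain $x(\log Z)^{A}$.

(b) Such an $n$ has a smooth divisor $d\in(Z_1^{1/3},Z_1^{1/2}]$. By Rankin's trick, the sum of $\rho(d)/d$ over these $d$ is negligible. Conclude by Lemma \ref{MeanSquare}, Cauchy--Schwarz and (a).

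(c) For $C=0$, Lemma \ref{MeanSquare} gives $O(x)$. With $C$ replaced by $CB$, Cauchy--Schwarz and (a) give $x\cL^{A+o(1)}$ with $A$ independent of $B$. H\"older's inequality then gives $x\cL^{A/B+o(1)}$, and $B$ is arbitrary.

(d) The terms $n=pm$ with $m\sim M$ contribute $\ll\min(p^{-1}+M^{-1},p^{-1/3}M^{2/3})\ll p^{-1/6}$.
\end{proof}

\subsection{The Shifted Convolution Problem}
Any power saving will suffice, so we use the argument of Venkatesh \cite[Lemma 3.1]{Ve}.

\begin{lemma}\label{Shifted}
Let $u,v\leqslant P$ be positive integers, let $T\geqslant1$ and $T_1,T_2\in[T/P,TP]$. Let $W_1,W_2$ be smooth, supported in $[\frac12,2]$, with $W_i^{(j)}\ll_j1$. Uniformly in $h\in\mathbb Z$,
$$\frac1{\sqrt{T_1T_2}}\sum_{um-vn=h}a(m)\overline{a(n)}W_1\Big(\frac m{T_1}\Big)W_2\Big(\frac n{T_2}\Big)=\delta_{h=0}\,\mathfrak c+O(P^AT^{-\kappa}).$$
The constant $\mathfrak c$ depends on $T,T_1,T_2$ only through $T_1/T_2$, and it vanishes unless $uv$ is a square.
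\end{lemma}
\begin{proof}
Let $n_x,a_y\in\mathrm{SL}_2(\mathbb R)$ act by $z\mapsto z+x$ and $z\mapsto yz$. Lift $f(uz)$ to a function $F$ on the metaplectic group, with $F(n_xa_y)=(uy)^{k/2}f(u(x+iy))$. It is bounded together with its derivatives, uniformly in $u$. For a suitable Schwartz function $\phi$, the function $F_1(g)=\int\phi(t)F(ga_{T/uT_1}n_t)\,dt$ satisfies
$$F_1(n_xa_{1/T})=T_1^{-1/2}\sum_m a(m)W_1(m/T_1)e(umx).$$
Define $F_2$ in the same way from $v,T_2,\overline{W_2}$. Then $\Phi=F_1\overline{F_2}$ is a function on $\mathrm{SL}_2(\mathbb R)$ whose derivatives are $P^{O(1)}$. It transforms under $\Gamma_0(Nuv)$ by the character $\leg{4uv}{\cdot}$. Our sum equals $\int_0^1\Phi(n_xa_{1/T})e(-hx)\,dx$. Let $\mathfrak c$ be the mean of $\Phi$ on $\Gamma_1(Nuv)\backslash\mathrm{SL}_2(\mathbb R)$. It has the stated properties.

By Selberg's $3/16$ theorem, matrix coefficients on these quotients decay polynomially, with an exponent independent of the level. The usual thickening of the closed horocycle then gives the case $h=0$. It does so for any smooth function on the quotient, with a polynomial loss in the level and in the derivatives.

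Let $h\neq0$ and $B\geqslant 1$. The integral is unchanged if $\Phi$ is replaced by
$$\Phi_B(g)=B^{-1}\int_0^B(\Phi(gn_t)-\mathfrak c)e(-ht/T)\,dt.$$
Mixing shows that $|\Phi_B|^2$ has mean $O(P^AB^{-\kappa})$. By Cauchy--Schwarz and the case $h=0$ for $|\Phi_B|^2$, the square of the integral is $\ll P^A(B^{-\kappa}+B^AT^{-\kappa})$. Take $B$ to be a small power of $T$.
\end{proof}

Fix a smooth dyadic partition of unity $\sum_LW(x/L)=1$, with $W\geqslant0$ supported in $(\frac12,2)$. The case $h=0$ gives, for $(u,v)=1$,
\begin{equation}\label{RS}
\sum_l\frac{a(ul)\overline{a(vl)}}{l}W\Big(\frac lL\Big)=C_f(u,v)\log2+O((uv)^AL^{-\kappa}).
\end{equation}
Here $C_f(1,1)=c(f)$, and $C_f(u,v)=0$ unless $u$ and $v$ are both squares. By Lemma \ref{MeanSquare}, $C_f(u,v)\ll\tau(uv)^A$.

\section{The Bilinear Form}

In this section $1\leqslant K\leqslant M$ and $\Delta=\min(K,M/K)$.

\begin{proposition}\label{Bilinear}
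For all complex numbers $\beta_n$,
$$\sum_{m\sim M}\Big|\sum_{n\sim K}\beta_na(mn)\Big|^2\ll MK\Delta^{-\kappa}(\log2M)^A\sum_n|\beta_n|^2.$$
\end{proposition}

Duke and Iwaniec \cite{DI} obtained a saving when $M>K^{2+\varepsilon}$. We need one already when $M/K$ is as small as $Z$.

\subsection{A Large Sieve Inequality}
We use the following result \cite[Proposition 14.1]{FI}. Let $D,R_1,R_2\geqslant1$. Let $\alpha(x_1,x_2)$ be supported on $R_i<x_i\leqslant2R_i$ with $(x_1,2x_2)=1$, and put $Q=R_1R_2$. Then
\begin{multline}\label{FI}
\sum_{\substack{D<n\leqslant2D\\ n\ \mathrm{odd}}}\ \sum_{b\,(n)}\Big|\sum_{\bar x_1x_2\equiv b\,(n)}\alpha(x_1,x_2)\leg{x_1}n\Big|^2\\
\ll_\varepsilon\big(D+D^{-1/2}Q+D^{1/3}Q^{2/3}(\log2Q)^4+(R_1+R_2)^{1/12}Q^{11/12+\varepsilon}\big)\sum\tau(x_1)|\alpha(x_1,x_2)|^2.
\end{multline}

\begin{lemma}\label{Sieve}
Fix $0<\eta<1$. Let $RS=2M$ with $M^{\eta/2}\leqslant S\leqslant R$. Let $\mathcal V$ be a set of primitive vectors $\bv=(c,d)$ with $|c|\leqslant S$ and $|d|\leqslant R$. For each odd $n\sim K$, let $\phi_n:\mathcal V\to\mathbb C$ satisfy
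\begin{equation}\label{Homog}
\phi_n(\bv')=\leg\lambda n\phi_n(\bv)\quad\text{whenever }\bv'\equiv\lambda\bv\pmod n.
\end{equation}
Let $\|\phi_n\|^2$ be the sum of $|\phi_n|^2$ over the image of $\mathcal V$ in $\mathbb P^1(\mathbb Z/n\mathbb Z)$. Then, with $\kappa=\kappa(\eta)$,
$$\sum_{\bv\in\mathcal V}\Big|\sum_n\phi_n(\bv)\Big|^2\ll M\Delta^{-\kappa}(\log2M)^A\sum_n\|\phi_n\|^2.$$
\end{lemma}
\begin{proof}
We may assume that $K\geqslant2$ and that $\mathcal V$ lies in one class modulo $2$. Choose a representative $\bv_\ell$ of each point $\ell$ of the projective line, and write $\bv\equiv\lambda(\bv)\bv_\ell$ for $\bv\in\ell$. By duality it suffices to show that, when $\sum|\omega_\bv|^2=1$,
\begin{equation}\label{Dual}
\sum_n\sum_\ell\Big|\sum_{\bv\in\ell}\omega_\bv\leg{\lambda(\bv)}n\Big|^2\ll M\Delta^{-\kappa}(\log2M)^A.
\end{equation}

For each pair $(n,\ell)$ there is an integer $0\leqslant t\ll\log^22M$ such that $(d+tc,2n)=1$ on $\ell$. Indeed, each prime factor of $2n$ excludes at most one class of $t$, so this follows from the bound for Jacobsthal's function \cite{I1}. We may thus fix $t$ and keep only the corresponding pairs. Put $x_1=d+tc$ and $x_2=c$. Then $\ell$ is determined by $\bar x_1x_2$ modulo $n$, and $\leg{\lambda(\bv)}n=\pm\leg{x_1}n$ with a sign depending only on $(n,\ell)$.

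Let $\mathcal E\subset\mathcal V$ be the set where $|x_1|\leqslant1$, $|x_2|\leqslant1$ or $\tau(|x_1|)>\Delta^{\eta/100}$. Off $\mathcal E$, we split according to signs and dyadic boxes and apply \eqref{FI}. The result is
$$\ll M(\log2M)^A\big(\Delta^{-1/3}+M^{\varepsilon-\eta/24}\big)\Delta^{\eta/100},$$
which is acceptable.

On $\mathcal E$ we open the square. Two vectors lie on the same $\ell$ exactly when $n$ divides their determinant. So the contribution is
$$\ll K+\max_\bv\sum_{\bv'\in\mathcal E,\ \bv'\ne\pm\bv}\tau(|\det(\bv,\bv')|).$$
For fixed $\bv$ the determinant is at most $B=|c|R+|d|S$ in size, and it takes each value $O(M/B)$ times. Hence the sum of $\tau^2$ over $\bv'\in\mathcal V\setminus\{\pm\bv\}$ is $\ll M\log^32M$. Since $|\mathcal E|\ll M\Delta^{-\eta/100}(\log2M)^A$, Cauchy--Schwarz completes the proof of \eqref{Dual}.
\end{proof}

\subsection{Proof of Proposition \ref{Bilinear}}
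Write $n=n_0n_1$ as in the proof of Lemma \ref{MeanSquare}, and let $\eta_0>0$ be small. By Cauchy--Schwarz and that lemma, the terms with $n_0>\Delta^{\eta_0}$ contribute $\ll MK\Delta^{-\eta_0/4}\|\beta\|^2$. For each remaining $n_0$, replace $f$ by $f_{n_0}$ and $K$ by $K/n_0$. Since $\eta_0$ can be chosen last, it suffices to treat squarefree $n$ prime to $N$, provided that the implied constant is polynomial in $N$ and $\|f\|_\infty$. We may also assume that $M$ is large.

Put $F_n=y^{k/2}f_n$ and $d\mu=y^{-2}dx\,dy$. By Parseval, our sum is
\begin{equation}\label{Strip}
\ll\int_{1/M}^{2/M}\int_0^1\Big|\sum_n\beta_nF_n(z)\Big|^2d\mu(z).
\end{equation}
Write $z=\gamma w$, with $\gamma\in\mathrm{SL}_2(\mathbb Z)$ and $w$ in the standard fundamental domain $\mathcal F$. Let $P=M^\eta$, with $\eta>0$ small.

\subsubsection{The points with $\Im w>M/P$}
Here $z=a/c+\zeta$ with $1\leqslant c\leqslant\sqrt{2P}$ and $|\zeta|\leqslant\sqrt{2P}/(cM)$. These points have $\mu$-measure $O(P)$.

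Put $d=(n,c)$, $n'=n/d$ and $h(z)=f_d(z+a\overline{n'}/c)$, so that $f_n(z)=h_{n'}(\zeta)$. The form $h$ is a sum of at most $N'=Ndc^2$ forms of level $N'$ with nebentypus, each of sup norm at most $\sqrt d\,\|f\|_\infty$. We have $(n',N')=1$, so Lemma \ref{Fricke} applies to each of them. It shows that the $m$-th normalized coefficient of $(h_{n'})^*$ is $\ll(NP)^{A}\|f\|_\infty\sqrt m$. Moreover
$$\Im\Big(\frac{-1}{N'n'\zeta}\Big)\geqslant\frac{M}{4N'KP}\geqslant\frac1{4N'P}.$$
Estimating the Fourier series trivially gives $F_n(z)\ll(NP)^A\|f\|_\infty$. So these points contribute $\ll(NP)^A\|f\|_\infty^2K\|\beta\|^2$ to \eqref{Strip}. This is acceptable if $\eta$ is small enough, and we now fix $\eta$.

\subsubsection{The points with $\Im w\leqslant M/P$}
Fix $w$ and put $Y=\Im w$. Since $\Im\gamma w\geqslant1/M$, the bottom row $\bv=(c,d)$ of $\gamma$ satisfies
$$|c|\leqslant S:=\sqrt{M/Y},\qquad|d|\leqslant R:=2\sqrt{MY}.$$
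Restrict $\bv$ to one class modulo $N$. Choose matrices $\gamma_\bv$ with these bottom rows, and call one of them $\gamma_0$. Let $\jmath$ be the theta cocycle of weight $k$, normalized to have modulus one, and put
$$\phi_n(\bv)=F_n(\gamma_\bv w)\,\jmath(\gamma_\bv\gamma_0^{-1},\gamma_0w)^{-1}.$$
The second factor does not depend on $n$.

If $\bv'\equiv\lambda\bv\pmod n$, then $\gamma_{\bv'}\gamma_\bv^{-1}\in\Gamma_0(Nn)$. Its lower right entry is $\equiv1\pmod N$ and $\equiv\lambda\pmod n$. By quadratic reciprocity, the nebentypus of $f_n$ takes the value $\leg\lambda n$ at this entry. Thus \eqref{Homog} holds.

Distinct points of $\mathbb P^1(\mathbb Z/n\mathbb Z)$ give distinct cosets of $\Gamma_0(Nn)$. So, by Lemma \ref{Fricke},
$$\int_{\mathcal F}\|\phi_n\|^2d\mu(w)\leqslant\int_{\Gamma_0(Nn)\backslash\mathbb H}|F_n|^2d\mu\ll N^2\|f\|_\infty^2K\log^22K.$$
We apply Lemma \ref{Sieve} to the functions $\beta_n\phi_n$, integrate over $w$, and sum over the classes modulo $N$. This proves the proposition.\qed

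\section{The Random Model}

Let $X$ be completely multiplicative, with the $X(p)$ independent and uniform on the unit circle. By Cauchy--Schwarz, for integers $m\geqslant1$,
\begin{equation}\label{Hyper}
\Big\|\sum c_nX(n)\Big\|_{2m}^2\leqslant\sum|c_n|^2\tau_m(n).
\end{equation}
A \emph{twist} is a completely multiplicative function $\xi$ of modulus one. A character modulo $q$ is viewed as a twist by giving it the value $1$ at $q$. A \emph{block} is a sum
$$D_f(I,\xi)=\cL^{-1/2}\sum_{(\log n)/\cL\in I}\frac{a_f(n)\xi(n)X(n)}{\sqrt n},$$
where $I\subset[0,2]$ is an interval and $f$ belongs to a fixed finite set of non-zero forms. All estimates below are uniform in the intervals and the twists. For two blocks we put
$$\Gamma(D,D')=\E\big(D\overline{D'}\mid X(p),\ p\leqslant Z\big).$$

\subsection{The Conditional Covariance}
The terms of $D\overline{D'}$ which survive in $\Gamma(D,D')$ are those with $n=ul$ and $n'=vl$, where $u,v$ are smooth and coprime. Let $\Gamma^\flat(D,D')$ be the part with $u,v\leqslant Z_1$. Define also
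$$V_f(X)=\sum_{(u,v)=1}C_f(u,v)\frac{X(u)\overline{X(v)}}{\sqrt{uv}}.$$

\begin{lemma}\label{Covariance}
The series $V_f$ converges in every $L^m$. It has all exponential moments and is almost surely positive. As $q\to\infty$, the following hold in every $L^m$:
\begin{enumerate}
\item[(a)] $\Gamma(D,D')-\Gamma^\flat(D,D')\to0$;
\item[(b)] $\Gamma(D,D')\to0$ if the two intervals are disjoint;
\item[(c)] $\Gamma(D,D)-|I|V_f(\xi X)\to0$ if $D=D_f(I,\xi)$.
\end{enumerate}
In particular, by Cauchy--Schwarz, every $\Gamma(D,D')$ is bounded in every $L^m$.
\end{lemma}
\begin{proof}
An even moment of a series in the $X(u)\overline{X(v)}$ can only increase when its coefficients are replaced by majorants. By \eqref{RS}, $V_f$ is majorized in this sense by a multiple of $|\sum_e\tau(e)^AX(e)^2/e|^2$. The inner series is a product of independent factors $1+O(1/p)$ of mean one. The $2m$-th moment of such a factor is $\exp O(m/p)$ for $p\leqslant m$, and $1+O(m^2/p^2)$ for $p>m$. This gives the convergence and the bound $\|V_f\|_m\ll(\log2m)^A$, hence the exponential moments.

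Consider any part of $\cL\,\Gamma(D,D')$ in which $n=ul$ is confined to a set $\mathcal A$. By Cauchy--Schwarz in $l$, the coefficient of $X(u)\overline{X(v)}$ is at most $b(u)b'(v)$. Here $b(u)^2=\sum_{ul\in\mathcal A}|a(ul)|^2/ul$, and $b'$ is defined likewise with the condition $vl\leqslant q^2$. By \eqref{Hyper} and Lemma \ref{Divisor}(a), this part has $L^m$ norm
$$\ll\cL^{1/2+o(1)}\Big(\sum_{n\in\mathcal A}|a(n)|^2\tau(s(n))^A/n\Big)^{1/2}.$$
With Lemma \ref{Divisor}(b), and the same argument for $v$, this proves (a). It also lets us discard the $n$ within a factor $Z_1^{A}$ of an endpoint of their range, which proves (b).

For (c), insert the dyadic partition in $l$. After the preceding reductions we are left with $(|I|\cL+O(\log Z_1))/\log2$ complete dyadic pieces, the same for all $u,v\leqslant Z_1$, each with $L\geqslant Z_1^{A}$. Now (c) follows from \eqref{RS}. It shows in particular that $V_f\geqslant0$.

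Finally, fix $p$ and write $V_f=\sum_jV_jX(p)^j$, with $V_j$ independent of $X(p)$. We have $\|V_j\|_2\ll p^{-|j|/3}$, so $V_f$ is almost surely real analytic in $X(p)$. Up to a null set, the event $V_f=0$ is therefore the event that all the $V_j$ vanish. This does not involve $X(p)$. As $p$ is arbitrary, the event has probability $0$ or $1$. Since $\E V_f=c(f)>0$, the probability is $0$.
\end{proof}

\subsection{Gaussian Moments}

\begin{proposition}\label{Wick}
Let $\mathbf D$ be a vector consisting of a fixed number of blocks, with conditional covariance matrix $\Gamma$. Let $\mathbf G$ be, conditionally on $X$, a centred circular complex Gaussian vector with covariance $\Gamma$. For every fixed polynomial $\Pi$,
$$\E\,\Pi(\mathbf D,\overline{\mathbf D},\Gamma)=\E\,\Pi(\mathbf G,\overline{\mathbf G},\Gamma)+o(1).$$
\end{proposition}
\begin{proof}
We first prove Wick's formula
\begin{equation}\label{WickFormula}
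\E\prod_{i\leqslant a}D_i\prod_{j\leqslant b}\overline{D'_j}=\delta_{a=b}\sum_{\pi\in S_a}\E\prod_i\Gamma(D_i,D'_{\pi(i)})+o(1).
\end{equation}
The left side is $\cL^{-(a+b)/2}$ times a sum over the solutions of $n_1\cdots n_a=n_1'\cdots n_b'$. We parametrize these by matrices, in the spirit of \cite{VW}. Each solution comes from a unique matrix $(e_{ij})$ of positive integers with row products $n_i$, column products $n'_j$, and
\begin{equation}\label{Coprime}
(e_{ij},e_{i'j'})=1\quad\text{whenever }i<i',\ j>j'.
\end{equation}
To see this, fill the matrix greedily from the top left corner, one prime at a time.

A \emph{line} is a row or a column. An entry is \emph{active} if it is not smooth. Split the sum into $\cL^{O(1)}$ classes by prescribing the set of active entries and the ranges $e_{ij}\sim E_{ij}$, where the $E_{ij}$ are powers of $2$. An entry is \emph{large} if $E_{ij}\geqslant Z$. Active entries are large. In Steps 1 and 2 we discard all classes in which the active entries do not form a permutation matrix.

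\smallskip
\noindent\textbf{Step 1: unbalanced lines.}
Suppose that some line, say the first row, has an entry of size $E\geqslant Z$ such that the sizes of its other entries have product $\geqslant EZ$. We claim that the class is negligible.

Remove the interval condition on $n_1$ by Mellin inversion, at the cost of a factor $O(\cL)$. Separate each condition \eqref{Coprime} by the identity
$$1_{(e,e')=1}=\E\prod_{p|e}(1+\varsigma_p)\prod_{p|e'}(1-\varsigma_p),$$
where the $\varsigma_p$ are independent random signs. Each entry $e$ then carries a weight of size at most $\tau(e)^A$. We attach this weight, and the restrictions defining the class, to the factor coming from its column.

Now fix the entries outside the first row. Each column factor becomes a function of one entry of that row. Group all the entries of the row except the distinguished one into a single variable, which costs further divisor weights. Proposition \ref{Bilinear} bounds the sum over the row by $Z^{-\kappa}\cL^A$ times the product of the weighted $\ell^2$ norms of the column factors. Apply Cauchy--Schwarz to the remaining entries, separating rows from columns. Every norm which arises is $\ll\cL^A$ by Lemma \ref{Divisor}(a). This proves the claim.

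\smallskip
\noindent\textbf{Step 2: the other classes.}
Now each line has at most two large entries. If it has two, their sizes are within a factor $Z$ of each other. By Cauchy--Schwarz, the class contributes at most
$$\prod_{\text{lines}}\Big(\sum|a(n)|^2/n\Big)^{1/2},$$
where the inner sum runs over the entries of the line and $n$ is their product. The entries which are not large divide $s(n)$. So, by Lemma \ref{Divisor}(a) and (c), this product is $\ll\cL^{o(1)}$. By Lemma \ref{Divisor}(b), it is negligible if an inactive entry has $E_{ij}>Z_1$.

Form the graph whose vertices are the $a+b$ lines and whose edges are the large entries. Within a component, all sizes agree up to a factor $Z^{O(1)}$. If $c$ components contain an active edge, the number of classes still to be considered is therefore $\ll\cL^{c}(\log Z_1)^{A}$. Unless the active entries form a permutation matrix, we have $2c\leqslant a+b-1$. The total normalized contribution is then $\ll\cL^{-1/2+o(1)}$.

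\smallskip
\noindent\textbf{Step 3: the main term.}
We are left with $a=b$ and a permutation $\pi$. Then $n_i$ and $n'_{\pi(i)}$ have the same rough part $t_i$. The normalized sum over \emph{all} solutions with this property is $\E\prod_i\Gamma(D_i,D'_{\pi(i)})$. If the $t_i$ exceed $1$ and are pairwise coprime, the active entries are exactly those of $\pi$. It remains to bound the other tuples $(t_i)$. For rough $t$, put
$$\mu(t)=\sum_f\sum_{\substack{s\text{ smooth}\\ st\leqslant q^2}}\frac{|a_f(st)|^2\tau(s)^A}{st}.$$
By H\"older's inequality and \eqref{Hyper}, a given tuple contributes at most $\cL^{-a}\prod\mu(t_i)$. Lemma \ref{Divisor} gives
\begin{equation}\label{Mu}
\sum_t\mu(t)\ll\cL^{1+o(1)},\qquad\mu(1)\ll\cL^{o(1)},\qquad\sum_{p>Z}\Big(\sum_{p|t}\mu(t)\Big)^2\ll Z^{-1/12}\cL^A.
\end{equation}
So the other tuples contribute $o(1)$, and \eqref{WickFormula} follows.

\smallskip
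\noindent\textbf{Step 4: factors from $\Gamma$.}
Write each such factor of a monomial as $\Gamma(D,D')=\E_\xi\, D^\xi\overline{D'^\xi}$. Here both blocks receive an extra random twist $\xi$, equal to $1$ at primes $\leqslant Z$ and uniform at the others. We use an independent $\xi$ for each factor. Apply \eqref{WickFormula}, which is uniform in the twists, and then average over them.

If two blocks have different extra twists, or only one of them has one, their covariance has mean square $\ll\cL^{-2}\sum_t\mu(t)^2$. This is $o(1)$ by \eqref{Mu}. Since all covariances are bounded in every $L^m$, only those pairings survive which match each $D^\xi$ with its own $D'^\xi$. These give the stated formula.
\end{proof}

\section{The Twisted Second Moment}

Fix a small $\delta>0$, depending only on our finite set of forms. A \emph{short density} is a function
$$w(X)=\sum_{u,v\leqslant q^\delta}c(u,v)X(u)\overline{X(v)},\qquad|c(u,v)|\leqslant q^\delta,$$
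which is non-negative for all $X$. We write $\E_\chi$ for the average over the characters modulo $q$. Inside $\E_\chi$, functions of $X$ are evaluated at $X=\chi$.

\begin{proposition}\label{Transfer}
Let $w$ be a short density, $\xi$ a character modulo $q$, and $I_0\subset[0,\delta]$ an interval. Then
$$\E_\chi\,w\,|A_f(\chi\xi)-D_f(I_0,\xi)|^2\ll\sup_I\ \E\,w\,|D_f(I,\xi)|^2+o(1).$$
The supremum is over the intervals $I\subset[0,2]\setminus I_0$, and the implied constant is absolute.
\end{proposition}
\begin{proof}
Translating $\chi$ and $X$ by $\bar\xi$ only changes the phases of the $c(u,v)$, so we may take $\xi=1$. Up to $O(q^{-1})$, the difference on the left is the sum defining $A_f$ with the range $I_0$ omitted. Insert the dyadic partition. The pieces with $L>q^{1+\delta}$ can be dropped. Let $S_1$ collect the pieces with $L\leqslant q^{1-2\delta}$, and $S_2$ the others.

When $\E_\chi w|S_i|^2$ is expanded, orthogonality imposes $um\equiv vn\not\equiv0\pmod q$. For $S_1$ this forces $um=vn$. For $S_2$, restoring the multiples of $q$ costs $O(q^{O(\delta)-1/3})$. We then have $um-vn=hq$ with $h\ll q^{2\delta}$. By Lemma \ref{Shifted}, with $T=q$ and $P=q^{2\delta}$, the terms with $h\ne0$ contribute $O(q^{O(\delta)-\kappa})$. So, if $\delta$ is small enough,
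$$\E_\chi w|S_i|^2=\E\,w|S_i|^2+o(1)\qquad(i=1,2).$$
The cutoff function of $S_i$ vanishes on $I_0$ and has absolutely bounded variation. Hence $S_i$ is an integral of admissible blocks $D_f(I,1)$ against a measure of bounded mass. Minkowski's inequality concludes the proof.
\end{proof}

\section{The Resonator}

We now prove Theorem \ref{Main}. Suppose that it fails. Then there is a sequence of primes $q\to\infty$, with characters $\chi_1,\dots,\chi_r$, along which the proportion in the theorem tends to $0$. For $1\leqslant i\leqslant r$, put
$$(h_i,\xi_i)=(f_i,\chi_i),\qquad(h_{r+i},\xi_{r+i})=(\tilde f_i,\chi_i\chi_\square).$$
By Lemma \ref{Covariance}, there is $C\geqslant1$ such that each $V_{h_i}$ lies in $[1/C,C]$ with probability at least $1-1/(4r)$.

\subsection{Choice of the Parameters}
Let $J$ be a large integer, to be fixed in terms of the forms and $H$ only. For $1\leqslant j\leqslant J$, set
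$$\alpha=\frac\delta{40J},\qquad I_j=(2^{-j}\alpha,2^{1-j}\alpha],\qquad I_0=\bigcup_{j=1}^JI_j,\qquad R=J\sqrt\alpha=\sqrt{\frac{J\delta}{40}}.$$
Let $\mathbf D_j=|I_j|^{-1/2}\big(D_{h_i}(I_j,\xi_i)\big)_{i\leqslant2r}$, and let $\Gamma_j$ be its conditional covariance matrix.

After passing to a subsequence, $\boldsymbol\Gamma=(\Gamma_1,\dots,\Gamma_J)$ converges in law, and with all moments, to a tuple $\boldsymbol\Gamma^\infty$ of positive semi-definite matrices. By Lemma \ref{Covariance}(c), the $i$-th diagonal entry of $\Gamma_j^\infty$ is the same for all $j$ and has the law of $V_{h_i}$. Hence $\boldsymbol\Gamma^\infty$ has exponential moments, and its support contains a point $\boldsymbol\Gamma^0$ whose diagonal entries all lie in $[1/C,C]$.

Every row of $J^{-1}\sum_j\Gamma^0_j$ has norm at least $1/C$. Choosing $\lambda\in\mathbb C^{2r}$ at random on the sphere $|\lambda|^2=1/(2rC)$, we therefore find a $\lambda$ such that
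\begin{equation}\label{z}
z:=J^{-1}\sum_j\Gamma_j^0\lambda\quad\text{satisfies}\quad|z_i|\geqslant c_0\quad(1\leqslant i\leqslant2r).
\end{equation}
Here $c_0>0$ depends only on $r$ and $C$. Note also that $\lambda^*\Gamma_j^0\lambda\leqslant1$. With $\exp_m(x)=\sum_{\nu\leqslant m}x^\nu/\nu!$, our resonator is
$$\mathcal R(\mathbf D)=\prod_{j=1}^J\exp_{10\cdot2^j}\big(2^{j/2}\lambda^*\mathbf D_j\big).$$
It is a Dirichlet polynomial of length at most $q^{20J\alpha}=q^{\delta/2}$.

\subsection{The Gaussian Computation}
Let $g$ be a standard complex Gaussian. For any polynomial $p$ and real $t$, the orthogonality of the powers of $g$ gives
$$\|(g-t)p(g)\|_2^2=\|p(g)\|_2^2+\|p'(g)-tp(g)\|_2^2.$$
Take $p(g)=\exp_m(tg)$ with $t^2\leqslant m/10$. The last term is then $t^{2m+2}/m!\leqslant1\leqslant\|p(g)\|_2^2$. Thus
\begin{equation}\label{Shift}
\E\,|p(g)|^2|g-t|^2\leqslant2\,\E\,|p(g)|^2.
\end{equation}

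For independent centred circular Gaussian vectors $\mathbf G_j$ with covariances $\Gamma_j$, define
$$\Psi(\boldsymbol\Gamma)=\E\,|\mathcal R(\mathbf G)|^2\geqslant1,\qquad
\Psi_i(\boldsymbol\Gamma)=\E\,|\mathcal R(\mathbf G)|^2\Big|\sum_j|I_j|^{1/2}G_{j,i}-Rz_i\Big|^2.$$
These are polynomials in the entries of $\boldsymbol\Gamma$.

\begin{lemma}\label{Gaussian}
We have $\Psi_i(\boldsymbol\Gamma^0)\leqslant C\,\Psi(\boldsymbol\Gamma^0)$.
\end{lemma}
\begin{proof}
Fix $j$ and put $v=\lambda^*\Gamma_j^0\lambda\leqslant1$. If $v>0$, write
$$\lambda^*\mathbf G_j=\sqrt v\,g,\qquad G_{j,i}=v^{-1/2}(\Gamma_j^0\lambda)_i\,g+G',$$
with $G'$ independent of $g$. The variances of the two summands add up to at most $C$. Apply \eqref{Shift} with $t=2^{j/2}\sqrt v$. Under the probability measure with density $|\mathcal R|^2/\Psi$, we find that $G_{j,i}-2^{j/2}(\Gamma_j^0\lambda)_i$ has mean square at most $2C$. If $v=0$, then $\Gamma_j^0\lambda=0$ and this is trivially true.

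Since $|I_j|^{1/2}2^{j/2}=\sqrt\alpha$, the shifts add up to $Rz_i$. The lemma follows from Minkowski's inequality, because $\sum_j|I_j|^{1/2}\leqslant\frac12$.
\end{proof}

\subsection{Localizing the Covariance}
By Lemma \ref{Gaussian} and continuity, the inequalities $\Psi_i+(\Gamma_1)_{ii}\Psi\leqslant3C\Psi$ hold on a neighbourhood $\mathcal O$ of $\boldsymbol\Gamma^0$. This neighbourhood has positive mass for the law of $\boldsymbol\Gamma^\infty$. That law has exponential moments, so polynomials are dense in its $L^4$ space. Approximating $1_{\mathcal O}$, we obtain a polynomial $U$, independent of $q$, such that for all $i\leqslant2r$
$$\E\big[|U|^2(\Psi_i+(\Gamma_1)_{ii}\Psi)\big](\boldsymbol\Gamma^\infty)\leqslant4C\mathcal W,\qquad\mathcal W:=\E\big[|U|^2\Psi\big](\boldsymbol\Gamma^\infty)>0.$$
Now put
$$w=\big|U(\boldsymbol\Gamma^\flat)\,\mathcal R(\mathbf D)\big|^2.$$
It has length $q^{\delta/2+o(1)}$ and coefficients $q^{o(1)}$, so it is a short density. Proposition \ref{Wick} and Lemma \ref{Covariance} give
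\begin{equation}\label{Mass}
\E\,w=\mathcal W+o(1),\qquad\E\,w^2=O(1).
\end{equation}
They also give, uniformly for intervals $I\subset[0,2]\setminus I_0$,
\begin{equation}\label{Concentration}
\E\,w|D_{h_i}(I_0,\xi_i)-Rz_i|^2\leqslant4C\mathcal W+o(1),\qquad\E\,w|D_{h_i}(I,\xi_i)|^2\leqslant8C\mathcal W+o(1).
\end{equation}
In \eqref{Mass}, and in the first bound of \eqref{Concentration}, all polynomials have length less than $q$. There we may replace $\E$ by $\E_\chi$.

\subsection{Conclusion of Theorem \ref{Main}}
Let $\nu$ be the probability measure on the characters modulo $q$ which is proportional to $w(\chi)$. By \eqref{Concentration} and Proposition \ref{Transfer}, for large $q$ in our sequence,
$$\int|A_{h_i}(\chi\xi_i)-Rz_i|^2\,d\nu\leqslant C_1\qquad(1\leqslant i\leqslant2r).$$
Here $C_1$ is an absolute multiple of $C$, so it does not depend on $J$. Outside a set of $\nu$-measure at most $1/4$, all $2r$ differences are thus at most $\sqrt{8rC_1}$.

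The coefficients of $w$ have $\ell^1$ norm at most $q^{3\delta}$. Hence the characters with some $\chi\chi_i\in\{1,\chi_\square\}$ have $\nu$-measure $o(1)$. For the same reason, Lemma \ref{AFE} and Weyl's criterion show that each $\epsilon_i=\epsilon_{f_i}(\chi\chi_i)$ becomes uniformly distributed on the circle under $\nu$. By \eqref{z},
$$|z_i+\epsilon_i\bar z_{r+i}|\geqslant c_0\,\big|\sin\arg(\epsilon_i\bar z_{r+i}/z_i)\big|.$$
Outside a set of $\nu$-measure at most $1/8+o(1)$, this is at least $c_0/(8r)$ for all $i\leqslant r$.

By Lemma \ref{AFE}, there is therefore a set $\mathcal S$ with $\nu(\mathcal S)\geqslant1/2$ on which
$$\cL^{-1/2}|L(\tfrac12,f_i,\chi\chi_i)|\geqslant\frac{c_0}{8r}\sqrt{\frac{J\delta}{40}}-2\sqrt{8rC_1}\qquad(1\leqslant i\leqslant r).$$
The constants $c_0$, $C_1$ and $\delta$ do not depend on $J$, so we may fix $J$ from the outset to make the right side exceed $H$. Finally, Cauchy--Schwarz and \eqref{Mass} give
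$$\frac{|\mathcal S|}{q-1}\geqslant\frac{(\E_\chi w)^2}{4\,\E_\chi w^2}\gg1.$$
This contradicts the choice of the sequence.\qed

\subsection{Conclusion of Theorem \ref{Moments}}
The lower bound follows from Theorem \ref{Main} with $r=1$. For the upper bound, apply Proposition \ref{Transfer} to $f$ and $\tilde f$, with $w=1$ and $I_0$ empty. Since $\E|D_f(I,\xi)|^2\ll1$, Lemma \ref{AFE} gives the case $\beta=2$. The other cases follow by H\"older's inequality.\qed

\end{document}
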